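\documentclass{article}

\usepackage{amsmath, amssymb, amsthm}
\usepackage{times}
\usepackage[noend]{algorithmic}
\usepackage{algorithm}

\title{Graeffe Iteration for All Polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{definition}{Definition}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sep}{sep}
\DeclareMathOperator{\lc}{lc}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\iu}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\maketitle

\begin{abstract}
The Tangent Graeffe Iteration of Malajovich and Zubelli solves a generic
polynomial of degree $d$ with $O(d^2)$ operations per step. Its
convergence is quadratic, after a delay that depends on the polynomial.
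Here we remove the genericity assumption and make the delay uniform.

We prove that all the roots of any polynomial, scaled into the unit
disc, can be approximated within $2^{-b}$ by a deterministic algorithm
with $O(d\log d\,(\log d+\log b))$ exact arithmetic operations and
comparisons. The best previous bound, due to Pan, is
$O(d\log^2 d\,(\log^2 d+\log b))$. We also prove a lower bound, which
shows that our number of nonscalar operations is optimal whenever $b$
lies between two fixed positive powers of $d$.

The tools are repeated squaring modulo the polynomial, a Newton diagram
read off the Euclidean algorithm, and a selection of roots by the
argument of the derivative.
\end{abstract}

\tableofcontents

\section{Introduction}

Root squaring is one of the oldest methods for solving an algebraic
equation, and it is still a component of the fastest ones. Its appeal
is that one polynomial product can double the number of correct digits
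of all the roots at once.

Malajovich and Zubelli~\cite{MZ} made this precise for {\em circle free}
polynomials, those whose distinct roots have distinct moduli (conjugate
pairs are allowed in the real case). Their main theorem states that $N$
steps of Tangent Graeffe Iteration, each made of $O(d^2)$ exact
operations, give all the roots with relative error $2^{-2^{N-C}}$. The
constant $C$ depends on the polynomial, and it is unbounded already in
degree two.

Bounds that are uniform in the polynomial have been obtained by other
means. Suppose that the roots lie in the unit disc and are wanted
within $2^{-b}$. Renegar~\cite{RENEGAR} showed that
$O(d^2\log d\log b+d^3\log d)$ operations suffice, and that $\log b$ is
the right order for fixed degree. Neff and Reif~\cite{NR} obtained
$O(d\log^5 d\log(db))$. To our knowledge the record is still the bound
\[
O\big(d\log^2 d\,(\log^2 d+\log b)\big)
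\]
of Pan~\cite{PAN96,PAN02}. When all the roots are real,
Reif~\cite{REIF} has $O(d\log^2 d\log(db))$. See also
Colbrook~\cite{COLBROOK} for a recent self-contained algorithm with a
larger exponent. The nearly linear methods split the polynomial
recursively, and pay for a full refinement of the factors at each of
$\log d$ levels.

We show that every polynomial can be solved for the price of
$O(\log(db))$ root squaring steps, each done by the fast Fourier
transform. Three ideas are involved:

\begin{itemize}
\item We square an arbitrary rational function $h$ of the roots, and
then run the Euclidean algorithm once. A Newton diagram cuts the list
of quotients into blocks, and each block gives a factor on whose roots
$|h|$ is almost constant.
\item The roots at which the derivative lies outside a given sector
meet every cluster of roots, at every scale. Hence a single factor, of
degree at most $3d/4$, supplies a good center for each root.
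\item Two rational functions of degree $O(d)$ assign all the roots to
their centers, whatever the depth of the clusters.
\end{itemize}

Squaring modulo a polynomial goes back to Sebasti\~ao e
Silva~\cite{SILVA}. Householder~\cite{HOUSEHOLDER} extended it to
functions of the roots and extracted factors by elimination; see also
\cite{BP,CARDINAL}. The determinants we use are those of the
quotient-difference algorithm~\cite[Chapter~7]{HENRICI}, and our way of
reading their diagram is modeled on~\cite{MZ} and on
Ostrowski~\cite{OSTROWSKI}. What we add here is a worst case analysis in
which all the factors come out of one quotient sequence.

The second idea replaces a device of~\cite{NR,PAN02}, where a root of a
high derivative serves as the center of one massive cluster. In the
third, even and odd scales are treated separately, a trick familiar
from Assouad's embedding theorem~\cite{ASSOUAD}.

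\subsection{Main Results}

As in the main theorem of~\cite{MZ}, arithmetic is exact. An
{\em operation} is a sum, difference, product, quotient or comparison of
real numbers, and a complex number is a pair of reals. We use no
transcendental operation, radical or random choice. The roots of unity
needed by the fast Fourier transform are available as constants. An
operation is {\em nonscalar} unless it is a sum, a difference, or a
product by a constant.

\begin{theorem}\label{main}
Let $f$ be any monic complex polynomial of degree $d\ge2$ whose roots
lie in the closed unit disc, and let $b\ge2$ be an integer.
Algorithm~\ref{alg:solve} returns $z_1,\dots,z_d$ such that
\[
|z_j-\zeta_j|\le2^{-b}\qquad(1\le j\le d)
\]
for some numbering $\zeta_1,\dots,\zeta_d$ of the roots, counted with
multiplicity. It performs $O(d\log d\,\log(db))$ operations, of which
$O(d\log(db))$ are nonscalar.
\end{theorem}

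For $b=d^{O(1)}$ this lowers Pan's $O(d\log^4d)$ to $O(d\log^2d)$, which
is the usual cost of expanding $\prod(z-\zeta_j)$ when the roots are
given. For every $b$ it saves at least a factor $\log d$. In the terms
of~\cite{MZ} we obtain:

\begin{corollary}
Let $f$ be any complex polynomial of degree $d\ge2$, and let
$\Lambda\ge1$ be a given integer such that the moduli of its roots lie
in $[2^{-\Lambda},2^\Lambda]$. For every integer $N\ge\log_2(d\Lambda)$,
all the roots can be computed with relative error at most $2^{-2^N}$ in
$O(Nd\log d)$ operations.
\end{corollary}

Indeed, apply Theorem~\ref{main} to $f(2^\Lambda z)$, made monic, with
$b=2^N+2\Lambda$. In the opposite direction, we prove:

\begin{theorem}\label{lower}
There are absolute constants $c,C_0>0$ with the following property. If
$d\ge C_0$ and $b\ge C_0\log_2d$, then every algebraic computation tree
that solves the problem of Theorem~\ref{main} performs, on some input,
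at least $c\,d\log\min(b,d)$ nonscalar operations.
\end{theorem}

Thus the nonscalar complexity of finding all the roots is
$\Theta(d\log d)$ in any range $d^{\alpha}\le b\le d^{\beta}$ with
$0<\alpha\le\beta$ fixed. We do not prove optimality for larger $b$;
see Section~\ref{final}.

\subsection{Where Tangent Graeffe Iteration Loses Time}

The $N$-th Graeffe iterate of $f$ has roots $\zeta_j^{2^N}$. Two roots
are told apart once the ratio of their moduli, raised to the power
$2^N$, is large.

\begin{example}
The polynomial with roots $1/2$ and $1/2+2^{-b/2}$ is circle free. About
$b/2$ squarings are needed to separate its roots, while we can afford
only $O(\log b)$. They would be separated at once if the origin were
moved to a suitable point of the cluster.
\end{example}

\begin{example}\label{cantor}
Let $d=2^k$, let $\delta>0$ be very small, and let the roots be the sums
$\pm\delta\pm\delta^2\pm\dots\pm\delta^k$. There are now $d/2$ close
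pairs, and each one needs its own origin. A descent through the
clusters passes $k$ levels, all of total degree $d$. Notice, however,
that $f'$ has opposite signs at the two roots of a pair. So the $d/2$
roots with $f'>0$ locate all the pairs.
\end{example}

Section~\ref{squaring} shows how to factor a polynomial according to the
values of a function, such as $f'$, at its roots. Section~\ref{centers}
extends the observation of Example~\ref{cantor} to arbitrary
configurations. The algorithm is assembled in Section~\ref{iteration},
where multiple roots are also dealt with. Theorem~\ref{lower} is proved
in Section~\ref{sec:lower}.

\section{Squaring Modulo a Polynomial}\label{squaring}

\subsection{Conventions}

We say that a procedure has {\em cost} $[n,N]$ if it performs
$O(Nn\log 2n)$ operations, of which $O(Nn)$ are nonscalar. Procedures of
costs $[n_1,N],[n_2,N],\dots$ have together the cost $[\sum n_i,N]$. The
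following facts are standard; see \cite[Chapters 2--3]{BCS},
\cite[Chapters 9--11]{GG} and~\cite{STRASSEN}.

\begin{itemize}
\item A product or a division with remainder in degree $O(n)$ has cost
$[n,1]$.
\item If the sum of all the degrees involved is $O(n)$, each of the
following has cost $[n,\log 2n]$: multiplying $O(n)$ polynomials or
$2\times2$ polynomial matrices; adding $O(n)$ fractions; reducing one
polynomial modulo $O(n)$ others. The last includes evaluation at $n$
points.
\item All the quotients of the Euclidean algorithm in degree $O(n)$,
together with any one remainder and its cofactors, are obtained at cost
$[n,\log 2n]$ by the Knuth--Sch\"onhage algorithm. This includes
greatest common divisors and modular inverses.
\end{itemize}

We write $\|p\|$ for the sum of the moduli of the coefficients of $p$,
and $\lc p$ for its leading coefficient. If $x$ is a simple root of a
polynomial, $\sep(x)$ is its distance to the nearest other root.

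Until the end of Section~\ref{separated}, we fix integers $d\ge2$ and
$B$, and set
\[
K=2^{18}d^7,\quad \eta=\frac1{2000\,d^3K^2},\quad \sigma=2^{-B},\quad
\eps=\sigma^{4d},\quad L=\log(dB).
\]
We assume that $B$ is so large that $\sigma\le\eta$.

\begin{definition}
A monic polynomial of degree between $1$ and $d$ is {\em tame} if its
roots are simple, lie in $|z|\le3$, and are at mutual distances at least
$\sigma$. An {\em $\eps$-factorization} of a tame polynomial $g$ is a
list of monic polynomials $g_1,g_2,\dots$ with the following property.
The roots of $g$ can be partitioned into {\em classes} $X_1,X_2,\dots$
so that the roots of $g_i$ are obtained by moving each point of $X_i$ by
at most $\eps$.
\end{definition}

\subsection{Algorithm and Main Statements}

\begin{proposition}\label{prop:split}
Let $g$ be tame of degree $n$, and let $h=U/V$, where $U$ and $V$ have
degree at most $n$. At cost $[n,L]$, Algorithm~\ref{alg:split} computes
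an $\eps$-factorization of $g$ and numbers $r_i>0$ with the following
property. If the class $X_i$ contains a root $x$ with $V(x)\ne0$ and
$\sigma^{2d}\le|h(x)|\le\sigma^{-2d}$, then
\[
\big||h(y)|-r_i\big|\le\eta\, r_i\qquad\text{for all } y\in X_i .
\]
\end{proposition}

Only the values of $U$ and $V$ at the roots matter. When the algorithm
is applied to a list of factors, we first reduce $U$ and $V$ modulo all
of them.

The algorithm uses $\Gamma=\sigma^{-\kappa d^2}$, where $\kappa\ge2$ is
a sufficiently large absolute integer constant, and the least power of
two $q$ such that $q\ge200\,d^3\eta^{-1}\log_2\Gamma$. Note that
$\log q=O(L)$.

\begin{algorithm}[!ht]
\caption{Split ($g$, $U/V$)}\label{alg:split}
\begin{algorithmic}
\STATE Output $\gcd(g,UV)$ with $r=1$, unless it is constant. Divide $g$
by it, and stop if $g=1$.
\STATE $H\leftarrow(U/V)^q\bmod g$, by repeated squaring
\STATE Compute the quotients of the Euclidean algorithm for $g$ and $H$.
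\STATE Compute the numbers $|D_k|^2$ of Lemma~\ref{hankel} and the cuts
of Definition~\ref{def:cut}.
\FOR{each pair $k=n_i<l=n_j$ of consecutive cuts}
\STATE Output the polynomial $Q_{ij}$ of Lemma~\ref{block}, with
$r\approx|D_l/D_k|^{1/(q(l-k))}$.
\ENDFOR
\end{algorithmic}
\end{algorithm}

Arguments can be recovered from three moduli. For a polynomial $h$, let
Sort$(g,h)$ be the following procedure. Run Split$(g,h)$. Each factor
comes with a number $r$. Split it with respect to $h-2r$, and split the
results with respect to $h-2\iu r$. A final factor has then received
three numbers $r,r',r''$, and we attach to it
\[
v=\frac{5r^2-r'^2}{4r}+\iu\,\frac{5r^2-r''^2}{4r}.
\]

\begin{proposition}\label{prop:sort}
Let $g$ be tame of degree $n$. Let $h$ be a polynomial of degree at most
$n$, with $|h'|\le\sigma^{-d}$ on $|z|\le3$ and
$\sigma^d\le|h|\le\sigma^{-d}$ at the roots of $g$. Assume that the
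intermediate factors are tame. Then {\em Sort}$(g,h)$ computes, at cost
$[n,L]$, a $3\eps$-factorization of $g$ and numbers $v_i$ such that
\[
|h(x)-v_i|\le25\,\eta\,|h(x)|\qquad\text{for all }x\in X_i .
\]
\end{proposition}

\subsection{Some Estimates about the Euclidean Scheme}

Let $g$ be tame of degree $n$, and let $H$ be prime to $g$ and of
smaller degree. Number the roots $x_m$ of $g$ so that the values
$H_m=H(x_m)$ satisfy
\[
|H_1|\ge|H_2|\ge\dots\ge|H_n|>0 .
\]

\begin{definition}
An index $k$ is a {\em gap} if $k\in\{0,n\}$ or
$|H_k|\ge\Gamma^2|H_{k+1}|$.
\end{definition}

The Euclidean algorithm starts from $R_0=g$, $R_1=H$, $T_0=0$, $T_1=1$.
If $Q_i$ is the quotient of $R_{i-1}$ by $R_i$, it sets
\[
R_{i+1}=R_{i-1}-Q_iR_i,\qquad T_{i+1}=T_{i-1}-Q_iT_i ,
\]
until $R_{I+1}=0$. Put $n_i=n-\deg R_i=\deg T_{i+1}$, so that
$0=n_0<n_1<\dots<n_I=n$. We have
\begin{equation}\label{values}
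R_i(x_m)=H_m\,T_i(x_m),\qquad R_iT_{i+1}-T_iR_{i+1}=\pm g .
\end{equation}

For $i<j$, run the same recurrence from $u_i=0$, $u_{i+1}=1$, and let
$Q_{ij}$ be $u_{j+1}$ made monic. It has degree $n_j-n_i$. Up to a
constant, it is an entry of the product of the matrices
$\left(\begin{smallmatrix}0&1\\1&-Q_m\end{smallmatrix}\right)$ for
$i<m\le j$.

\begin{lemma}\label{block}
If $k=n_i$ and $l=n_j$ are gaps and $k<l$, then $Q_{ij}$ has exactly one
root within $\eps$ of each of $x_{k+1},\dots,x_l$.
\end{lemma}

\begin{proof}
Write $X\lesssim Y$ for $X\le\sigma^{-cd}Y$, where $c$ is an absolute
constant independent of $\kappa$. If $\deg p\le d$, then
$|p(x_m)|\lesssim\|p\|$. Conversely, by Lagrange's formula,
$\|p\|\lesssim\max|p(x_m)|$, where the maximum is over any set of more
than $\deg p$ roots.

Scale the pair $(R_{j+1},T_{j+1})$ to a pair $(R,T)$ with $T$ monic. If
$l=n$, then $R=0$ and $T=g$. Otherwise $\deg R<n-l$, so (\ref{values})
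and interpolation at $x_{l+1},\dots,x_n$ give
$\|R\|\lesssim|H_{l+1}|\,\|T\|$. Hence
$|T(x_m)|\lesssim\Gamma^{-2}\|T\|$ for $m\le l$. Interpolating at these
$l$ points, we get
\[
\Big\|T-\prod_{m\le l}(z-x_m)\Big\|\lesssim\Gamma^{-2}\|T\| .
\]
The product has norm at most $4^d$, so $\|T\|\le2\cdot4^d$ if $\kappa$
is large. Therefore
\[
\Big\|T-\prod_{m\le l}(z-x_m)\Big\|\lesssim\Gamma^{-2},\qquad
\|R\|\lesssim|H_{l+1}| .
\]

Next scale $(R_i,T_i)$ to a pair $(\tilde R,\tilde T)$ with $\tilde R$
monic. If $k=0$, then $\tilde T=0$ and $\tilde R=g$. Otherwise
$\deg\tilde T<k$ and $\deg \tilde R=n-k$, and the same argument with
$1/H_m$ in place of $H_m$ gives
\[
\Big\|\tilde R-\prod_{m>k}(z-x_m)\Big\|\lesssim\Gamma^{-2},\qquad
\|\tilde T\|\lesssim|H_k|^{-1} .
\]

The sequence $m\mapsto R_iT_m-T_iR_m$ satisfies the Euclidean
recurrence, and its terms of index $i$ and $i+1$ are $0$ and $\pm g$.
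Thus it equals $\pm g u_m$. Taking $m=j+1$ and comparing leading
coefficients, we obtain
\[
g\,Q_{ij}=\tilde R\,T-\tilde T R .
\]
The last term is zero or has norm
$\lesssim|H_{l+1}/H_k|\le\Gamma^{-2}$. With
$\Pi=\prod_{k<m\le l}(z-x_m)$, it follows that
$\|g\,(Q_{ij}-\Pi)\|\lesssim\Gamma^{-2}$. Since $|g|\ge1$ on $|z|=4$,
the maximum principle gives $|Q_{ij}-\Pi|\lesssim\Gamma^{-2}$ on
$|z|\le4$. On the circle of radius $\eps$ about a root of $\Pi$ we have
$|\Pi|\ge\eps(\sigma/2)^d\ge\sigma^{6d}$. For large $\kappa$, Rouch\'e's
theorem applies.
\end{proof}

To find the gaps we need a substitute for the coefficients of the
Graeffe iterate. Define
\[
\langle u,v\rangle=\sum_m\frac{H_m\,u(x_m)\,v(x_m)}{g'(x_m)},\qquad
D_k=\det\big(\langle z^a,z^{a'}\rangle\big)_{0\le a,a'<k},\qquad D_0=1 .
\]

\begin{lemma}\label{hankel}
We have
\begin{equation}\label{sylvester}
D_k=\sum_{S\subset\{1,\dots,n\},\ |S|=k}\pm\,
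\frac{\prod_{m\in S}H_m}{\prod_{m\in S,\,m'\notin S}(x_m-x_{m'})} .
\end{equation}
Moreover, $D_k=0$ unless $k$ is one of the $n_i$, and
\[
|D_{n_i}|=|D_{n_{i-1}}|\,\big|\lc R_i/\lc T_i\big|^{\,n_i-n_{i-1}} .
\]
\end{lemma}

\begin{proof}
Both facts are classical. The first is the Cauchy--Binet formula
combined with Vandermonde's determinant. For the second, (\ref{values})
gives $\langle T_i,z^a\rangle=\sum_mR_i(x_m)x_m^a/g'(x_m)$. This is $0$
for $a\le n_i-2$, and $\lc R_i$ for $a=n_i-1$. The polynomials
$z^aT_i/\lc T_i$, for $1\le i\le I$ and $0\le a<n_i-n_{i-1}$, are monic
of degrees $0,\dots,n-1$. So the $D_k$ are the leading minors of their
Gram matrix. That matrix is block diagonal. Its $i$-th block vanishes
above the antidiagonal, and the antidiagonal entries are
$\lc R_i/\lc T_i$.
\end{proof}

\subsection{A Criterion for Gaps}

\begin{definition}\label{def:cut}
The {\em Newton diagram} of $(g,H)$ is the least concave function
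$\varphi$ on $[0,n]$ such that $\varphi(k)\ge\log_\Gamma|D_k|$ for all
$k$. An index $k$ is a {\em cut} if $k\in\{0,n\}$ or the slope of
$\varphi$ drops by at least $10d^2$ at $k$.
\end{definition}

\begin{lemma}\label{criterion}
Every cut is a gap and is one of the $n_i$. If $k<l$ are consecutive
cuts and $k<m\le l$, then
\[
\Big|\log_\Gamma|H_m|-\frac{\log_\Gamma|D_l/D_k|}{l-k}\Big|\le20\,d^3 .
\]
\end{lemma}

\begin{proof}
Let $e_m=\log_\Gamma|H_m|$, and let $E$ be the concave piecewise linear
function with $E(k)=e_1+\dots+e_k$. In (\ref{sylvester}), the
coefficient of each product $\prod H_m$ has modulus between $6^{-d^2}$
and $\sigma^{-d^2}$. Hence each of these moduli is at least $2/\Gamma$,
and their sum is at most $\Gamma$. It follows that
$\log_\Gamma|D_k|\le E(k)+1$ for all $k$. If $k$ is a gap, the term
$S=\{1,\dots,k\}$ dominates:
\[
|D_k|\ge2\,\Gamma^{E(k)-1}-\Gamma\cdot\Gamma^{E(k)-2}=\Gamma^{E(k)-1} .
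\]
In particular $D_k\ne0$, so every gap is one of the $n_i$.

Between consecutive gaps the slopes of $E$ differ by at most $2d$, so
$E$ exceeds its chord by at most $2d^2$. Therefore
\[
E-1-2d^2\le\varphi\le E+1 ,
\]
and the slope of $\varphi$ on $[m-1,m]$ is within $4d^2$ of $e_m$. For
$0<k<n$ we conclude that $e_k-e_{k+1}\ge2d^2$ if $k$ is a cut, and
$e_k-e_{k+1}\le18d^2$ if it is not. Thus cuts are gaps. Between
consecutive cuts $k<l$ the numbers $e_m$ differ by at most $18d^3$, and
their mean is within $2$ of $\log_\Gamma|D_l/D_k|/(l-k)$.
\end{proof}

\subsection{Proof of Propositions~\ref{prop:split} and~\ref{prop:sort}}

\begin{proof}[Proof of Proposition~\ref{prop:split}]
Nothing is claimed about the number $r$ of the exact factor
$\gcd(g,UV)$. After its removal, $H$ is well defined and prime to $g$.
By Lemmas~\ref{block} and~\ref{criterion}, the output is an
$\eps$-factorization.

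Let $k<l$ be consecutive cuts and let $w=|D_l/D_k|^{1/(q(l-k))}$. By
Lemma~\ref{criterion} and the choice of $q$,
\[
\big|\ln|h(x_m)|-\ln w\big|\le\eta/10\qquad(k<m\le l).
\]
Put $\lambda=1+\eta/10$. We take $r=\lambda^u$, where $u$ is the largest
integer with $|u|\le100\,dB/\eta$ and $\lambda^u\le w$, and we take
$r=1$ if there is none. If the class contains a root $x$ as in the
statement, then $r\le w<\lambda r$. Hence
$|\ln(|h(x_m)|/r)|\le\eta/5$, which implies the required inequality.

It remains to count. Computing $H$ and the quotients has cost $[n,L]$.
Since $\lc R_i=\prod_{m\le i}(\lc Q_m)^{-1}$ and
$\lc T_i=\pm\prod_{m<i}\lc Q_m$, Lemma~\ref{hankel} gives all the
$|D_k|^2$ in $O(n)$ operations. The abscissas are already ordered, so
one scan finds $\varphi$ and the cuts with $O(n)$ tests on slopes. No
logarithm is needed (compare~\cite{COLBROOK}): after clearing
denominators, a test compares products of powers of $\Gamma$ and of
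three numbers $|D_k|^2$, with exponents $d^{O(1)}$. This takes
$O(\log d)$ operations.

Likewise, $\lambda^u\le w$ means
$(\lambda^{2q(l-k)})^u\le|D_l/D_k|^2$. With a table of repeated squares,
$u$ is found digit by digit in $O(L)$ operations per class. Finally, the
$Q_{ij}$ involve disjoint blocks of quotients, so together they cost
$[n,\log 2n]$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sort}]
Let $x$ be a root of $g$, and let $r,r',r''$ be the numbers of its
class. Then $||h(x)|-r|\le\eta r$. In the second and third rounds, $x$
has been replaced by a point $\tilde x$ within $2\eps$ of it, and
\[
|h(\tilde x)-h(x)|\le2\eps\sigma^{-d}\le\eta r .
\]
So $|h(\tilde x)-2r|$ and $|h(\tilde x)-2\iu r|$ lie in $[r/2,4r]$, and
Proposition~\ref{prop:split} applies. It gives $r'\le5r$ and
$||h(x)-2r|-r'|\le6\eta r$. From the identity
\[
4r\Re h=|h|^2+4r^2-|h-2r|^2
\]
we get $|\Re(h(x)-v)|\le(3+54)\eta r/4\le15\eta r$. The imaginary part
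is bounded in the same way, and $15\sqrt2\,r\le25|h(x)|$.
\end{proof}

\section{Computation of the Centers}\label{centers}

\subsection{Main Statements}

By Proposition~\ref{prop:sort}, sorting with respect to $z-a$ isolates a
root $x$ as soon as $|x-a|$ is a small fraction of $\sep(x)/\eta$. We
need a set that contains such a center $a$ for every root, and a way to
tell each root which center is its own. The next two statements provide
them.

\begin{proposition}\label{prop:sector}
Let $g$ be monic of degree $n\ge2$, with simple roots. Let $X$ be a set
of roots at which the argument of $g'$ is within $\pi/3$ of a fixed
direction, and let $Y$ be the set of the other roots. Then $Y$ is not
empty, and every root $x$ satisfies
\[
\dist(x,Y)\le4n^2\sep(x) .
\]
\end{proposition}

Put $s_j=8K^{-j}$ for $j\in\mathbb Z$.

\begin{definition}
Let $A\subset\mathbb C$ be finite and let $\nu\in\{0,1\}$. A point $z$ is
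{\em of type $\nu$} if $s_{j+2}/2\le\dist(z,A)\le s_{j+1}$ for some
$j\equiv\nu\pmod2$.
\end{definition}

\begin{proposition}\label{prop:label}
Let $A$ be a set of $m$ points in $|z|\le4$, at mutual distances at
least $\sigma/2$, where $1\le m\le d$. Let $\nu\in\{0,1\}$. At cost
$[m,L]$ one can compute polynomials $U,V$ of degree $O(m)$, and a list
$a_1,a_2,\dots$ of at most $2m$ points of $A$, with the following
property. For every $z$ of type $\nu$ we have $V(z)\ne0$, and there is
an index $\ell$ such that
\[
\Big|\frac{U(z)}{V(z)}-\ell\Big|\le\frac14,\qquad
|z-a_\ell|\le2dK^2\dist(z,A) .
\]
\end{proposition}

\subsection{Proof of Proposition~\ref{prop:sector}}

\begin{proof}
There is a number $\omega$ of modulus one such that
$\Re(\omega/g'(y))\ge1/(2|g'(y)|)$ for all $y\in X$. We may assume that
$x\in X$. As in the classical minimum modulus theorems, we rotate the
other roots about $x$ onto a ray, and set
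\[
p(r)=\prod_{y\ne x}\Big(1-\frac r{|y-x|}\Big).
\]
On the circle $|z-x|=r$ we have $|g(z)|\ge r\,|g'(x)|\,|p(r)|$.

Let $R=\dist(x,Y)$, with $R=\infty$ if $Y$ is empty. If $0<r<R$ and
$p(r)\ne0$, then all the roots inside this circle belong to $X$. The
residue theorem gives
\[
\frac1{2|g'(x)|}\le\Re\sum_{|y-x|<r}\frac\omega{g'(y)}
\le\Big|\frac1{2\pi}\oint_{|z-x|=r}\frac{dz}{g(z)}\Big|
\le\frac1{|g'(x)|\,|p(r)|} .
\]
Hence $|p|\le2$ on $[0,R)$. Since $p$ is not constant, $R$ is finite.
Markov's inequality states that a real polynomial of degree at most $n$
satisfies $|p'|\le2n^2R^{-1}\max|p|$ on an interval of length $R$. Now
$p(0)=1$, $p(\sep(x))=0$ and $\sep(x)\le R$. Therefore
$1\le4n^2\sep(x)/R$.
\end{proof}

\subsection{Rational Indicator Functions}

\begin{lemma}\label{indicator}
Let $s>0$, and let $P$ be a set of $n$ points, $1\le n\le d$, of
diameter at most $2ds$. At cost $[n,L]$ one can compute a fraction
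$\chi$, with numerator and denominator of degree $O(n)$, such that
\begin{align*}
|\chi(z)|&\le1/(16d^2)&&\text{if }\dist(z,P)\ge s,\\
|\chi(z)-1|&\le1/(16d^2)&&\text{if }\dist(z,P)\le4s/K .
\end{align*}
In both cases the denominator does not vanish at $z$.
\end{lemma}

\begin{proof}
Take a square grid of mesh $s/8$ through a point of $P$. For each
$p\in P$, mark a grid point nearest to it. For a marked point $c$, let
$n_c$ be the number of points of $P$ within $s/2$ of $c$. Each $p$ is
counted for $O(1)$ grid points, so $\sum n_c=O(n)$.

Consider the circles about $c$ of radii $(1+u/n_c)s/8$, for
$u=0,\dots,n_c$. A point of $P$ is at distance less than $s/(16d)$ from
at most one of them, and from none unless it is counted in $n_c$. So one
of these circles is at distance at least $s/(16d)$ from $P$. Let $r_c$
be its radius and $\Delta_c$ the open disc it bounds. The discs
$\Delta_c$ cover $P$, and all their points are within $3s/8$ of $P$.
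They and the sets $P\cap\Delta_c$ are found by binary search and
sorting, in $O(n\log d)$ operations.

Let $\tau=1/(64d^3)$, and define
\[
\beta_c(z)=\prod_{p\in P\cap\Delta_c}
\frac{r_c\,(z-p)}{r_c^2-\overline{(p-c)}\,(z-c)},\qquad
\gamma_c=\frac{\beta_c}{\beta_c+\tau},\qquad
\chi=1-\prod_c\gamma_c .
\]
The degree of $\chi$ is at most $\sum n_c$, and expanding it has cost
$[n,\log 2n]$. Each factor of the Blaschke product $\beta_c$ has modulus
at most $1$ in $\Delta_c$ and at least $1$ outside. In particular,
\begin{equation}\label{outside}
|\gamma_c(z)-1|\le2\tau\qquad\text{if }z\notin\Delta_c .
\end{equation}
If $\dist(z,P)\ge s$, this holds for all the marked points, and there
are at most $d$ of them. So
$|\chi(z)|\le(1+2\tau)^d-1\le4d\tau=1/(16d^2)$.

Now let $|z-p|\le4s/K=\tau^2s/(16d)$ for some $p\in P$. Then $z$ and $p$
lie in the same discs $\Delta_c$. For such a disc, the factor that
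belongs to $p$ shows that
\[
|\beta_c(z)|\le\frac{|z-p|}{r_c-|p-c|}\le\tau^2,
\]
and so $|\gamma_c(z)|\le2\tau$. There is at least one such disc, and
(\ref{outside}) holds for the others. Hence
$|\chi(z)-1|\le2\tau(1+2\tau)^d\le4\tau$. In both cases
$\beta_c(z)\ne-\tau$ for all $c$. The numerator and the denominator of
$\beta_c$ have no common zero, so the denominator of $\chi$ does not
vanish at $z$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:label}}

\begin{proof}
A {\em $j$-cluster} is a connected component of the graph on $A$ that
joins points at distance at most $s_j$. Its diameter is at most
$(m-1)s_j$, and its distance to the rest of $A$ exceeds $s_j$. For
$j\le0$ the only cluster is $A$. Let $\mathcal F$ be the family of the
sets that are $j$-clusters for some $j\equiv\nu\pmod 2$. Any two of them
are nested or disjoint, so there are fewer than $2m$. Number them by
labels $\ell(C)=1,2,\dots$, and choose $a_{\ell(C)}\in C$.

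For $C\ne A$ in $\mathcal F$, let $j(C)$ be the least $j\equiv\nu$ for
which $C$ is a $j$-cluster. The {\em parent} $C^+$ of $C$ is the
$(j(C)-2)$-cluster that contains it. Let $P_C$ consist of one point from
each $(j(C)+2)$-cluster inside $C$. Then $|P_C|$ is $1$ or the number of
children of $C$, so $\sum|P_C|=O(m)$. Let $\chi_C$ be given by
Lemma~\ref{indicator} for $P=P_C$ and $s=s_{j(C)}/2$, and put
\[
\frac UV=\ell(A)+\sum_{C\ne A}\big(\ell(C)-\ell(C^+)\big)\,\chi_C ,
\]
where $V$ is the product of the denominators.

Let $z$ be of type $\nu$, with $j$ as in the definition, and let $a$ be
a point of $A$ nearest to $z$. There are three cases.
\begin{enumerate}
\item If $j(C)\ge j+2$, then $\dist(z,P_C)\ge s_{j+2}/2\ge s_{j(C)}/2$.
\item If $j(C)\le j$ and $a\notin C$, then
$\dist(z,P_C)\ge s_{j(C)}-s_{j+1}\ge s_{j(C)}/2$.
\item If $j(C)\le j$ and $a\in C$, then
$\dist(z,P_C)\le s_{j+1}+d\,s_{j(C)+2}\le2s_{j(C)}/K$.
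\end{enumerate}
So $V(z)\ne0$. Up to an error $1/(16d^2)$, the value $\chi_C(z)$ is $0$
in the first two cases and $1$ in the third. Let $C_z$ be the
$j$-cluster of $a$. The sets in the third case are $C_z$ and its
ancestors, with $A$ excluded. The sum therefore telescopes to
$\ell(C_z)$, with an error at most $(2d)^2/(16d^2)=1/4$. Also,
\[
|z-a_{\ell(C_z)}|\le s_{j+1}+(m-1)s_j\le dK^2s_{j+2}\le2dK^2\dist(z,A).
\]

A Euclidean minimum spanning tree of $A$ can be found in $O(m\log 2m)$
operations~\cite[Section~6.1]{PS}. The $j$-clusters are its components
after deleting the edges longer than $s_j$. For each edge, find the
largest $j\equiv\nu$ such that its length is at most $s_j$. Since
$|j|=O(B)$, this takes $O(\log B)$ operations with a table of repeated
squares of $K$. Sort the edges, and merge components in order of
decreasing $j$. This yields the tree $\mathcal F$, the numbers $j(C)$
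and $s_{j(C)}$, and the sets $P_C$ in $O(mL)$ operations. As
$\sum|P_C|=O(m)$, the fractions $\chi_C$ and their sum have degree
$O(m)$ and cost $[m,L]$.
\end{proof}

\section{The Iteration}\label{iteration}

\subsection{Polynomials with Separated Roots}\label{separated}

\begin{algorithm}[!ht]
\caption{Roots ($g$)}\label{alg:roots}
\begin{algorithmic}
\IF{$n=\deg g$ is $1$}
\STATE \textbf{return} the root of $g$
\ENDIF
\STATE \COMMENT{~Find the centers, by a single recursive call.~}
\STATE Run Sort$(g,g')$. Choose a closed quadrant such that the factors
whose number $v$ lies in it have total degree at least $n/4$.
\STATE $g^*\leftarrow$ the product of the other factors
\STATE $A\leftarrow\text{Roots}(g^*)+\sigma/2$
\STATE \COMMENT{~Start again from $g$, and send each root to its center.~}
\STATE $\mathcal L\leftarrow(g)$
\FOR{$\nu\leftarrow0$ to $1$}
\STATE Compute $U,V$ and $a_1,a_2,\dots$ by Proposition~\ref{prop:label}.
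\STATE Replace each $p$ in $\mathcal L$ by the factors from
Split$(p,U/V)$.
\STATE Replace each $p$ in $\mathcal L$ by the factors from
Sort$(p,z-a_\ell)$, where $\ell$ is the index nearest to the number $r$
of $p$.
\ENDFOR
\STATE \textbf{return} the roots of the polynomials in $\mathcal L$,
which are all linear
\end{algorithmic}
\end{algorithm}

\begin{proposition}\label{prop:roots}
Let $F$ be monic of degree $d$, with simple roots in $|z|\le2$ at mutual
distances at least $2\sigma$. Then Algorithm~\ref{alg:roots} returns the
roots of $F$ within $8\eps$, at cost $[d,L]$.
\end{proposition}

\begin{proof}
The parameters $d$ and $B$ stay fixed during the recursion, whose depth
is less than $d$. The roots of any factor that occurs are obtained from
distinct roots of $F$ by at most $3d+8$ moves of size $\eps$. Since
$(3d+8)\eps\le\sigma/2$, all these factors are tame. We show by
induction on $n$ that each call returns the roots of its argument $g$
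within $8\eps$. Let $n\ge2$.

At the roots of $g$ we have $\sigma^d\le|g'|\le6^d$, and
$|g''|\le d^26^d$ on $|z|\le3$. So Proposition~\ref{prop:sort} applies
to $h=g'$. Let $X$ be the union of the classes in the chosen quadrant,
and $Y$ the set of the other roots. On $X$, the argument of $g'$ is
within $\pi/3$ of the bisector of the quadrant. By
Proposition~\ref{prop:sector}, $Y$ is not empty, so
$1\le\deg g^*\le3n/4$. By induction, $A$ is obtained from $Y+\sigma/2$
by moving each point by at most $11\eps$. In particular, $A$ satisfies
the hypotheses of Proposition~\ref{prop:label}.

Let $x$ be a root of $g$. The loop consists of eight rounds of Split, so
every position $\tilde x$ that $x$ takes in it is within $8\eps$ of $x$.
We have $\dist(x,Y+\sigma/2)\ge\sigma/2$ and $\sep(x)\ge\sigma$. Together
with Proposition~\ref{prop:sector}, this gives
\begin{equation}\label{distA}
\sigma/4\le\dist(\tilde x,A)\le4d^2\sep(x)+\sigma/2+19\eps
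\le5d^2\sep(x) .
\end{equation}
By the first inequality, Proposition~\ref{prop:sort} applies to all the
calls Sort$(p,z-a_\ell)$.

Choose $j$ so that $\frac34s_{j+2}<\dist(x,A)\le\frac34s_{j+1}$, and let
$\nu\equiv j\pmod 2$. Since $8\eps\le\dist(x,A)/4$, every position of
$x$ is of type $\nu$. Consider the pass $\nu$ of the loop. Let $\ell$ be
the index that Proposition~\ref{prop:label} assigns to the position of
$x$ at the start of this pass. By Proposition~\ref{prop:split}, the
number $r$ of its class satisfies $|r-\ell|<1/2$. So the algorithm sorts
this class with respect to $z-a_\ell$. At that moment, by (\ref{distA}),
the position $\tilde x$ satisfies
\[
|\tilde x-a_\ell|\le2dK^2\cdot5d^2\sep(x)+\eps\le11\,d^3K^2\sep(x) .
\]
If $\tilde y$ falls in the same class of this sort as $\tilde x$, then
$|\tilde x-\tilde y|\le25\eta(|\tilde x-a_\ell|+|\tilde y-a_\ell|)$.
Hence
\[
|\tilde x-\tilde y|\le51\,\eta\,|\tilde x-a_\ell|<\sep(x)/2 .
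\]
But the position of any other root is at least
$\sep(x)-16\eps>\sep(x)/2$ away from $\tilde x$. Thus $x$ ends up in a
linear factor, and the induction is complete.

Apart from the recursion, a call of degree $n$ has cost $[n,L]$. The
degrees of all the calls add up to at most $4d$.
\end{proof}

\subsection{The Main Algorithm}

An arbitrary $f$ will be replaced by $f-t$, where $t$ is small and not
too close to any critical value of $f$. A random $t$ would do. To choose
it deterministically, we compute the few critical values that matter by
solving an equation of less than half the degree. Set
\[
n=\Big\lfloor\frac{d-1}2\Big\rfloor,\qquad
\delta=\frac{2^{-b}}{4d},\qquad \rho=\frac{\delta^d}4,\qquad
\theta=\frac\rho{16\,d^2\,3^d} .
\]
From now on, $q$ is the least power of two with
$2^{-q}\le(\theta/3)^d/10$. Thus $q=O(d^3b)$.

\begin{lemma}\label{critical}
Let $f$ be as in Theorem~\ref{main}. At cost $[d,\log(db)]$ one can
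compute $t_*\in\{0,3\rho\}$ and a polynomial $W$ of degree exactly $n$,
with roots in $|z|\le2^{q+1}$, such that every critical point $c$ of $f$
with $|f(c)-t_*|\le\rho$ lies within $\theta$ of a root of $W$.
\end{lemma}

The proof is given in Section~\ref{proof-critical}.

\begin{algorithm}[!ht]
\caption{Solve ($f$, $b$)}\label{alg:solve}
\begin{algorithmic}
\IF{$d=\deg f\le1$}
\STATE \textbf{return} the root of $f$, if there is one
\ENDIF
\STATE Compute $t_*$ and $W$ by Lemma~\ref{critical}.
\STATE $W_1\leftarrow W(2^{q+1}z)$, made monic
\STATE $(\alpha_1,\dots,\alpha_n)\leftarrow
2^{q+1}\cdot\text{Solve}(W_1,\,2q+1)$
\STATE Choose $t=t_*+u\rho/(2d)$, with $u\in\{0,\dots,d-1\}$, so that
$|t-\Re f(\alpha_j)|\ge\rho/(4d)$ for all $j$.
\STATE $B\leftarrow$ the least integer with
$2^{-B}\le\min\big(\eta,\ \rho/(32\,d\,4^d)\big)$
\STATE \textbf{return} Roots$(f-t)$
\end{algorithmic}
\end{algorithm}

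\begin{proof}[Proof of Theorem~\ref{main}]
We argue by induction on $d$. The $\alpha_j$ approximate the roots of
$W$ within $2^{-q}\le\theta$. Each $\alpha_j$ excludes at most one value
of $u$, which is found by binary search. Since $n<d$, a suitable $t$
exists.

Let $c$ be a critical point, so that $|c|\le1$ by the Gauss--Lucas
theorem. If $|f(c)-t_*|>\rho$, then $|f(c)-t|>\rho/2$. Otherwise $c$ is
within $2\theta$ of some $\alpha_j$. As $|f'|\le d\,3^d$ on $|z|\le2$,
we get $|f(c)-f(\alpha_j)|\le\rho/(8d)$. In either case, $f(c)$ lies
outside the open disc $\Delta$ of center $t$ and radius $\rho/(8d)$.

If $|w|\le4\rho=\delta^d$, every root of $f-w$ is within $\delta$ of a
root of $f$, and so lies in $|z|\le2$. This holds for all $w\in\Delta$.
Since $\Delta$ contains no critical value, every root $x$ of $f-t$ is
simple, and is the value at $t$ of a holomorphic branch of $f^{-1}$ on
$\Delta$, bounded by $2$. Cauchy's estimate gives
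\[
\frac\rho{16d}\le|f'(x)|\le4^d\sep(x) .
\]
Hence $\sep(x)\ge2\cdot2^{-B}$. By Proposition~\ref{prop:roots}, the
output approximates the roots of $f-t$ within $8\eps\le2^{-b-1}$.

As $w$ goes from $0$ to $t$, the roots of $f-w$ move continuously in the
union of the discs of radius $\delta$ about the roots of $f$. The
components of this union have diameter at most $2d\delta=2^{-b-1}$. So
the roots of $f-t$ match those of $f$, with multiplicity, within
$2^{-b-1}$. This proves the error bound.

Since $B=O(d^2b)$, the cost apart from the recursive call is
$[d,\log(db)]$. At depth $k$ of the recursion, the degree is at most
$2^{-k}d$ and the precision parameter is at most $d^{O(k)}b$. That level
has cost $[2^{-k}d,(k+1)\log(db)]$. As $\sum(k+1)2^{-k}$ converges, the
total cost is $[d,\log(db)]$.
\end{proof}

\subsection{Proof of Lemma~\ref{critical}}\label{proof-critical}

\begin{proof}
Compute $U=f^q\bmod f'$ and $V=(f-3\rho)^q\bmod f'$ by repeated
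squaring. We first find polynomials $P,R$ of degree at most $n$, not
both zero, with
\begin{equation}\label{pade}
R\,V\equiv P\,U\pmod{f'} .
\end{equation}
Let $G=\gcd(V,f')$, and let $e$ be the degree of $f_1=f'/G$. If
$e\le n$, take $P=0$ and $R=f_1$. Otherwise note that $V/G$ is prime to
$f_1$, and apply the Euclidean algorithm to $f_1$ and
$U(V/G)^{-1}\bmod f_1$. Let $R$ be the first remainder of degree at most
$n$, possibly zero. Its cofactor $T$ is nonzero, has degree at most
$e-n-1$, and satisfies $R\,(V/G)\equiv TU\pmod{f_1}$. Then $P=GT$ has
degree at most $d-2-n\le n$, and (\ref{pade}) holds.

Let $\|p\|_*$ be the sum of the absolute values of the real and
imaginary parts of the coefficients, so that
$\|p\|\le\|p\|_*\le\sqrt2\,\|p\|$. Scale the pair so that
$\max(\|R\|_*,\|P\|_*)=1$. If $\|R\|_*=1$, put $W=R$ and $t_*=0$.
Otherwise put $W=P$ and $t_*=3\rho$.

Let $c$ be a critical point with $|f(c)-t_*|\le\rho$. Then $|c|\le1$,
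and (\ref{pade}) reads
\[
R(c)\,(f(c)-3\rho)^q=P(c)\,f(c)^q .
\]
The value $f(c)$ is at least $2\rho$ away from the other element of
$\{0,3\rho\}$. Therefore $|W(c)|\le2^{-q}$.

If the coefficient of $z^n$ in $W$ has modulus less than $2^{-q}$,
replace it by $2^{-q}$. Now $W$ has degree $n$, and by Cauchy's bound
its roots have modulus at most $1+2^q$. Moreover $\|W\|\ge1/2$ and
$|W(c)|\le3\cdot2^{-q}$. Suppose that no root $\alpha$ of $W$ lies
within $\theta$ of $c$. Then
$1+|\alpha|\le2+|c-\alpha|\le3|c-\alpha|/\theta$ for each of them, and
\[
\|W\|\le|\lc W|\prod_\alpha(1+|\alpha|)\le(3/\theta)^n\,|W(c)|\le3/10 .
\]
This is a contradiction. (For $n=0$, it shows that no such $c$ exists.)
The cost is that of $O(\log q)$ modular products and of $O(1)$ runs of
the Euclidean algorithm.
\end{proof}

\section{A Lower Bound}\label{sec:lower}

We use the theorem of Ben-Or~\cite{BENOR} in the following form
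\cite[Chapter~11]{BCS}. If a computation tree decides membership in a
subset of $\mathbb R^n$ with at most $T$ nonscalar operations on every
path, then that subset has at most $2^{O(T+n)}$ connected components.

A root finder returns the roots in an order of its own choosing, and
sorting them would already cost $d\log d$. We shall therefore use its
output only through the symmetric function
$\Phi(f)=\sum_j|\zeta_j|^2$. A few values of $\Phi$ suffice to test
whether all the roots lie on a large grid.

\subsection{A Grid Defined by Two Polynomials}

Let $k\le d$ be larger than a suitable absolute constant, and put
\[
m=\lfloor d/k\rfloor,\qquad w=(2z)^m,\qquad h_1(z)=w^k,\qquad
h_2(z)=(w-\iu)^k .
\]
Both $h_1$ and $h_2$ have degree at most $d$. Let
$\psi=(\Im h_1)^2+(\Im h_2)^2$ and $\mu=(2^kd)^{-C_1}$, where $C_1$ is a
large absolute constant.

\begin{lemma}\label{grid}
There is a set $Z$ of at least $c_1kd$ points in $|z|\le5/8$, where
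$c_1>0$ is absolute, such that:
\begin{enumerate}
\item The points of $Z$ are at mutual distances at least $2\mu$.
\item Within distance $\mu$ of $Z$ we have $|h_1|,|h_2|\le1/\mu$.
\item For $z_0\in Z$, we have $\psi(z_0)=0$, and $\psi\ge\mu^9$ on the
circle $|z-z_0|=\mu^3$.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $w\mapsto(\arg w,\arg(w-\iu))$ has an invertible differential at
$w=1$, because $(w-\iu)/w$ is not real there. Fix a closed disc about
$1$, of radius at most $1/4$, on which it is a diffeomorphism. This disc
contains $\Omega(k^2)$ points at which both arguments are multiples of
$\pi/k$, and they are at mutual distances $\Omega(1/k)$. Let $Z$ be the
set of their preimages under $z\mapsto w$. It has
$\Omega(k^2m)=\Omega(kd)$ points, all with $3/8\le|z|\le5/8$, and $\psi$
vanishes on it.

Two points of $Z$ with the same $w$ are $\Omega(1/m)$ apart. Two points
with different $w$ are $\Omega(1/(km))$ apart, since $|dw/dz|=O(m)$ on
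the disc $|2z|^m\le5/4$. This gives part~1. Within $1/(8m)$ of $Z$ we
have $|w|\le2$, so $|h_1|,|h_2|\le3^k$. This gives part~2 and, by
Cauchy's estimate, $|h_1''|,|h_2''|\le1/\mu$ within distance $\mu$ of
$Z$.

At $z_0\in Z$, the values $h_1,h_2$ are real and of modulus at least
$2^{-k}$, and $|dw/dz|\ge1$. The differentials of $\Im h_1$ and
$\Im h_2$ at $z_0$ are those of $\arg w$ and $\arg(w-\iu)$, multiplied
by $kh_1(z_0)$ and $kh_2(z_0)$. So the differential of
$(\Im h_1,\Im h_2)$ multiplies lengths by at least $\mu$. By Taylor's
formula, $\sqrt\psi\ge\mu^4-\mu^5$ on $|z-z_0|=\mu^3$, and part~3
follows.
\end{proof}

\subsection{Proof of Theorem~\ref{lower}}

\begin{proof}
Take $k=\min(d,\lfloor b/(64C_1)\rfloor)$. If $C_0$ is large, then $k$
exceeds any prescribed constant, and $2^{-b}\le\mu^{32}$. Suppose that a
tree solves the problem with at most $T$ nonscalar operations.

Identify the monic polynomials of degree $d$ with $\mathbb R^{2d}$. For
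a set $S\subset Z$ of $d$ points, let $\Omega_S$ consist of the
polynomials with one root in each of the discs $|z-z_0|\le\mu^3$,
$z_0\in S$. These sets are compact and pairwise disjoint. By
Lemma~\ref{grid}, the function $\Psi(f)=\sum_j\psi(\zeta_j)$ vanishes at
$f_S=\prod_{z_0\in S}(z-z_0)$, and is at least $\mu^9$ on the boundary
of $\Omega_S$. We now approximate $\Psi$ on all the $\Omega_S$ by one
procedure.

Let $f\in\Omega_S$, let $h$ be $h_1$ or $h_2$, and let $u=hf'\bmod f$.
Then
\[
\frac{f+\lambda u}f=1+\lambda\sum_j\frac{h(\zeta_j)}{z-\zeta_j} .
\]
On the circle of radius $\mu/2$ about a root of $f$, the sum has modulus
at most $2d/\mu^2<\mu^{-3}$. By Rouch\'e's theorem, for
$|\lambda|\le\mu^3$ the monic polynomial $f+\lambda u$ has exactly one
root $\zeta_j(\lambda)$ within $\mu/2$ of each $\zeta_j$. This root is
holomorphic in $\lambda$, lies in the unit disc, and has derivative
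$-h(\zeta_j)$ at $\lambda=0$. Its $n$-th Taylor coefficient $c_n$
satisfies $|c_n|\le\mu^{-3n}$. For $\lambda=\mu^{11}$ we obtain
\[
\frac14\sum_{l=0}^3|\zeta_j(\iu^l\lambda)|^2
=\sum_{n\equiv n'\ (\mathrm{mod}\ 4)}c_n\overline{c_{n'}}\,
\lambda^{n+n'}
=|\zeta_j|^2+\lambda^2|h(\zeta_j)|^2+O(\mu^{32}).
\]
Summing over $j$,
\[
\sum_j|h(\zeta_j)|^2=\lambda^{-2}
\Big(\frac14\sum_{l=0}^3\Phi(f+\iu^l\lambda u)-\Phi(f)\Big)
+O(d\mu^{10}) .
\]
One run of the tree, followed by $O(d)$ products, gives a value of
$\Phi$ within $O(d\mu^{32})$. So five runs give the left hand side
within $O(d\mu^{10})$. Furthermore, $\sum_jh(\zeta_j)^2$ is the
coefficient of $z^{d-1}$ in $h^2f'\bmod f$. Like $u$, it is computed
exactly with $O(d)$ nonscalar operations. Since
$2(\Im h)^2=|h|^2-\Re (h^2)$, we obtain $\Psi(f)$ with $O(T+d)$
nonscalar operations. The error is $O(d\mu^{10})$, which is less than
$\mu^9/2$ if $C_1$ is large.

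Accept $f$ if the computed value is less than $\mu^9/2$. To define this
test on all of $\mathbb R^{2d}$, reject whenever a run is about to
divide by zero or to exceed $T$ nonscalar operations. Every $f_S$ is
accepted, and the boundary of every $\Omega_S$ is rejected. So the $f_S$
lie in different components of the accepted set. By Ben-Or's theorem,
\[
2^{O(T+d)}\ge\binom{|Z|}d\ge(c_1k)^d .
\]
Since $k$ is large, $T=\Omega(d\log k)=\Omega(d\log\min(b,d))$.
\end{proof}

\section{Final Remarks}\label{final}

\begin{itemize}
\item The Fourier transform enters only through polynomial products. If
a product in degree $d$ takes $M(d)$ operations, with the usual
regularity assumptions~\cite{GG}, the total count in Theorem~\ref{main}
is $O(M(d)\log(db))$. Any faster multiplication carries over.

\item The results concern exact arithmetic. The intermediate numbers are
very large, and we claim nothing about bit complexity or about stability
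in floating point. Unlike the algorithm of~\cite{MZ}, this one has not
been implemented.

\item For $b\ge d$, Theorem~\ref{lower} and the bound of
Renegar~\cite{RENEGAR} show that both $d\log d$ and $\log b$ are
unavoidable in the number of operations. When $b$ grows faster than
every power of $d$, we do not know whether $d\log b$ nonscalar
operations are necessary. Our method cannot decide this, since the
reduction of Section~\ref{sec:lower} works equally well with an oracle
for the exact roots.
\end{itemize}

\end{document}
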